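# Universality of the Moduli Spaces of Constant $Q$-Curvature Metrics on Punctured Spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in each sufficiently large dimension $n$, every finite simplicial complex is a homotopy retract of the moduli space of complete, constant $Q$-curvature metrics on the $n$-sphere with $k$ punctures, for all large $k$. The same is true for a suitable fixed set of punctures, and for constant scalar curvature. The proof reduces the equation to the equilibrium of a network in hyperbolic space, which we design to simulate a logical circuit.

**Contents.** 1. Introduction. 2. Preliminaries. 3. The Approximate Solution. 4. Linear Analysis. 5. Nonlinear Analysis. 6. Local Uniqueness. 7. Topology of the Moduli Spaces.

## 1. Introduction

Complete conformal metrics of constant positive scalar curvature on a finitely punctured sphere were constructed by Schoen [Sch] and by Mazzeo and Pacard [MP]. Caffarelli, Gidas and Spruck [CGS] determined their ends, and Pollack [Pol] proved a compactness theorem. Mazzeo, Pollack and Uhlenbeck [MPU] showed that their moduli space is locally a real analytic variety. The parallel theory for the fourth-order $Q$-curvature is developed in [Lin, FK, JX, ADR, AWY, CRS].

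Much less is known about the global topology of these spaces. For the analogous surfaces of constant mean curvature, the moduli space with three ends and genus zero is a ball [GKS]. Aiken, Caju, Ratzkin and Silva Santos [ACRS] used end-to-end gluing to address the non-contractibility of the $Q$-curvature moduli space. They detect topology through the forgetful map, which records the conformal configuration of the punctures; see [Bot] for the space of such configurations. Here we show that in high dimensions every finite homotopy type appears as a retract, already within one fibre of the forgetful map.

We treat both curvatures at once. Let $\sigma\in\{1,2\}$, $\alpha=\frac{n-2\sigma}{2}$ and $p=\frac{n+2\sigma}{n-2\sigma}$. On the round sphere $(\mathbf S^n,\mathring g)$, let
$$P=1-\tfrac{4}{n(n-2)}\Delta\quad(\sigma=1),\qquad P=\Big(1-\tfrac{4}{n(n-2)}\Delta\Big)\Big(1-\tfrac{4}{(n+2)(n-4)}\Delta\Big)\quad(\sigma=2)$$
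be the normalized conformal Laplacian and Paneitz operator. The metric $u^{2/\alpha}\mathring g$ has the scalar curvature ($\sigma=1$) or the $Q$-curvature ($\sigma=2$) of the round sphere exactly when
$$Pu=u^p.\tag{1.1}$$

The *unmarked moduli space* $\mathcal M_k$ consists of the pairs $(\Lambda,u)$ in which $\Lambda\subset\mathbf S^n$ has $k$ points and $u>0$ solves (1.1) on $\mathbf S^n\setminus\Lambda$ and defines a complete metric. A sequence converges if the punctures converge and the functions converge locally uniformly away from them. The *marked moduli space* $\mathcal M_\Lambda$ is the subspace with fixed punctures $\Lambda$. The quotient $\widehat{\mathcal M}_k$ of $\mathcal M_k$ by the Möbius group is the space of isometry classes.

**Theorem 1.1.** *There is an integer $n_0$ with the following property. Let $\sigma\in\{1,2\}$, let $n\ge n_0$, and let $X$ be a nonempty finite simplicial complex. For every sufficiently large $k$ there are a set $\Lambda\subset\mathbf S^3\subset\mathbf S^n$ of $k$ points and continuous maps $\iota$ and $r$ such that the composition*
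$$X\xrightarrow{\ \iota\ }\mathcal M_\Lambda\longrightarrow\mathcal M_k\longrightarrow\widehat{\mathcal M}_k\xrightarrow{\ r\ }X$$
*is homotopic to the identity. The image of $X$ lies in a compact open subset of $\widehat{\mathcal M}_k$.*

**Corollary 1.2.** *Fix $n\ge n_0$. The following statements hold for $\mathcal M_k$, for $\widehat{\mathcal M}_k$, and for suitable marked spaces with $k$ punctures.*

1. *Every finitely presented group is a retract of the fundamental group of a path component, for all large $k$.*
2. *For each $j\ge1$, every finitely generated abelian group is a direct summand of $H_j(\,\cdot\,;\mathbf Z)$, for all large $k$.*
3. *Each Betti number, including the number of components, tends to infinity with $k$.*

**Remark 1.3.**

- The dimension $n_0$ does not depend on $X$. It is very large, and we do not estimate it. The theorem says nothing about small $n$ or small $k$.
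- No nondegeneracy is assumed, and the results of [ACRS] are not used. That paper works with the Gromov–Hausdorff topology; our statements refer to the topology defined above.
- Universality theorems of this kind go back to Mnëv [Mn], and for linkages to Kapovich and Millson [KM]. Schnider and Weber [SW] proved one for Boolean formulas. We know of no earlier one for these moduli spaces.

Our solutions are close to sums of round metrics, or *bubbles*, which are indexed by points of hyperbolic space. Reducing the equation to a balance of forces between bubbles is the method of Schoen [Sch] and Kapouleas [Kap]. Networks of long chains of bumps appear in the work of Ao, Musso, Pacard and Wei [AMPW].

We take $1/n$ as the small parameter. For large $n$, bubbles at a fixed small distance already interact weakly, so networks may contain loops and right angles. In the limit $n\to\infty$, a chain can be attached to the side of another only if its bubbles are spaced at least as widely. This inequality lets us confine a network and make it compute.

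Section 2 collects background, and Section 3 constructs the network. Sections 4 and 5 carry out the reduction, uniformly in $n$ and in the size of the network, and solve the reduced problem. Section 6 shows that every solution near one of ours is again one of ours. This is what allows $r$ to be defined on the whole moduli space in Section 7.

## 2. Preliminaries

### 2.1. Delaunay metrics and an upper bound

We quote two facts.

**(F1)** Every $(\Lambda,u)\in\mathcal M_k$ satisfies $u\le C(n)\operatorname{dist}(\cdot,\Lambda)^{-\alpha}$.

See [Pol] for $\sigma=1$ and [ADR] for $\sigma=2$. The latter assumes nonnegative scalar curvature, which is automatic. Indeed, by [JX, Lemma 2.1] the equation holds distributionally across $\Lambda$. In stereographic coordinates $u$ is therefore a multiple of $|x|^{4-n}*u^p$, and Cauchy–Schwarz gives $-\Delta u\ge\frac2{n-4}|\nabla u|^2/u$.

**(F2)** In cylindrical coordinates about a puncture, the Hamiltonian (the dilational Pohozaev integral) is independent of the cross-section. A bounded nonnegative solution on the whole cylinder is zero, round, or a *Delaunay solution*. A Delaunay solution depends only on the axial variable, and is constant or periodic with one maximum per period. The Hamiltonian vanishes on the zero and round solutions. It is nonzero on Delaunay solutions and determines them up to translation.

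See [CGS, MPU] for $\sigma=1$ and [Lin, FK, ADR] for $\sigma=2$.

### 2.2. Bubbles

Let $\mathbf H=\mathbf H^{n+1}$ be the hyperboloid in Minkowski space, with ideal boundary $\mathbf S^n$. For $y=(y_0,\vec y)\in\mathbf H$, the bubble $U_y(\theta)=(y_0-\vec y\cdot\theta)^{-\alpha}$ solves (1.1). Let $\theta_y$ be the unit vector at $y$ pointing to $\theta$. The map $\theta\mapsto\theta_y$ identifies the metric of $U_y$ with the unit sphere of $T_y\mathbf H$. Write $\mu_y=U_y^{p+1}d\theta$ for its normalized volume and $P_y$ for its operator, so that $P(U_y\phi)=U_y^pP_y\phi$.

Let $e_{yz}$ be the unit vector at $y$ pointing to $z$. With $d=d(y,z)$ and $t=\theta_y\cdot e_{yz}$,
$$\rho_{yz}:=U_z/U_y=(\cosh d-t\sinh d)^{-\alpha}.$$
Put $t_0=\tanh(d/2)$ and $\Psi(d)=\log\cosh(d/2)$. Then
$$e^{-2\Psi(d)}(\cosh d-t\sinh d)=1-t^2+(t-t_0)^2.\tag{2.1}$$
Under $\mu_y$, the density of $t$ is comparable to $\sqrt n\,(1-t^2)^{n/2-1}$. Hence
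$$\int\rho_{yz}\,d\mu_y\le C\sqrt n\,e^{-2\alpha\Psi(d)}.\tag{2.2}$$

### 2.3. Regular sets

**Definition 2.1.** Fix $h\in(0,\frac1{10})$ and $K\ge1$. A set $Y\subset\mathbf H$ is *regular* if:

1. the distance between two distinct points is either in $[0.9h,1.1h]$ or at least $1.2h$; in the first case the pair is a *link*, written $y\sim z$, and every point belongs to a link;
2. every segment with ends in $Y$ lies within distance $K$ of $Y$;
3. each ball of radius $r$ contains at most $Ke^{Kr}$ points of $Y$.

When we deal with regular sets, the constants $c,C>0$ depend only on $h$ and $K$, and $n$ is large in terms of them. The symbol $o(1)$ refers to $n\to\infty$, uniformly in $Y$.

**Lemma 2.2.** *There is $K_1\ge100$ such that, if $y,z\in Y$ and $K_1\le r\le d(y,z)$, then some $v\in Y$ with $d(y,v)\le r/2+K$ satisfies $U_v\ge e^{nr/5}\min(U_y,U_z)$ on $\mathbf S^n$.*

*Proof.* The function $U_m^{-1/\alpha}$ is linear in $m$. For the point $m\in[y,z]$ at distance $r/2$ from $y$, this gives $U_m^{-1/\alpha}\le3e^{-r/2}\max(U_y^{-1/\alpha},U_z^{-1/\alpha})$. Take $v\in Y$ within $K$ of $m$, so that $U_v\ge e^{-\alpha K}U_m$. ∎

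Call $z\ne y$ *near* $y$ if $d(y,z)\le K_1$, and *far* otherwise. The sum $\sum U_y$ converges off the limit set of $Y$. With $\pi_y=U_y/\sum U_z$, the lemma gives
$$\min(\pi_y,\pi_z)\le e^{-nd(y,z)/5}\ \text{ for far pairs},\qquad \sum_z\pi_z^{1/2}\le C.\tag{2.3}$$

If two regular sets share a point $y$, define
$$\mathfrak d_y(Y,Y')=\sup_{v\in Y\cup Y'}e^{-3d(y,v)}\min\{1,\ d(v,Y)+d(v,Y')\}.$$

## 3. The Approximate Solution

This section involves only hyperbolic geometry. None of its constants depends on $X$, $k$ or $n$.

### 3.1. Circuits

Put $A(x)=\max(0,4x-3)$. A *circuit* is a finite set of real variables subject to *gates* of four kinds:
$$x'=A(x),\qquad x'=A(1-x),\qquad x''=A(\max(x,x')),\qquad x=1.$$
An *approximate solution* satisfies each gate with error at most $1/5$.

**Lemma 3.1.** *There is a circuit, containing a variable $x_v$ for each vertex $v$ of $X$, with these properties.*

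1. *In an approximate solution, some $x_v$ exceeds $3/4$, and the vertices with $x_v\ge1/4$ span a simplex.*
2. *For $\zeta\in X$ with barycentric coordinates $\zeta_v$, the values $x_v=\zeta_v/\max_w\zeta_w$ extend to an exact solution in $[0,1]$, continuous in $\zeta$.*
3. *The variables can be placed in $\mathbf H^2$ so that each unit ball contains a universally bounded number of them and each gate has diameter at most $1$.*

*Proof.* From $x_v$ run two wires, starting with $A(x_v)$ and $A(1-x_v)$ and continuing by gates $x'=A(x)$. A *clause* on a set of wires is a chain of gates $x''=A(\max(x,x'))$ that taps them in turn and ends with the gate $x=1$. Impose one clause on all the first wires. For each set of vertices that is not a simplex, impose a clause on its second wires.

In an approximate solution, a gate whose arguments of $A$ are at most $3/4$ has output at most $1/5$. This gives (1). The value $1$ propagates exactly, which gives (2).

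For (3), number the vertices and the clauses. In the upper half-plane, run the wires of $v$ down from $(v,1)$, and run the $j$th clause along the horocycle at height $e^{-j}$. Insert gates $x'=A(x)$ to make the steps short. A unit ball meets boundedly many of these curves. ∎

The equation $m=\max(x,x')$ says that $x^+=m-x$ and $x^-=m-x'$ are *complementary*:
$$x^+\ge0,\qquad x^-\ge0,\qquad x^+x^-=0.$$
With auxiliary variables, each gate is thus a fixed system of complementary pairs and affine relations among at most three variables. It suffices to impose these relations with a sufficiently small fixed error.

### 3.2. Rails and gauges

Fix $\mathbf H^2\subset\mathbf H^4\subset\mathbf H$ and a closed surface group $\Gamma$ acting on $\mathbf H^2$, hence on $\mathbf H^4$. The translates of a fundamental polygon are called *cells*.

A *rail* is a line or ray $a(s)$ in $\mathbf H^4$, parametrized by arclength. Rays occur only in *tripods*. A tripod consists of two opposite rays $c_\pm$ and a perpendicular *stem* $c_0$, with a common centre.

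A *motion* replaces each rail by a geodesic $\hat a(s)$ in $\mathbf H$ of constant speed $\lambda_a$. The rays of a tripod must keep a common centre. Their speeds and unit initial directions must satisfy, for some $b_->0$ and $b_0\ge0$,
$$\lambda_+=\lambda_-\le\lambda_0,\qquad e_++b_-e_-+b_0e_0=0,\qquad b_0(\lambda_0-\lambda_+)=0.\tag{3.1}$$

A *gauge from $a$ to $b$* is a segment from $a(s)$ to $b(t)$ together with a closed interval $I$. The rails must be skew, meaning not coplanar, and the segment must meet both within one degree of a right angle. A motion *obeys* the gauge if
$$d(\hat a(s),\hat b(t))/\lambda_a\in I.$$
Write $L=L(s,t)$ for the length of the segment. The gauge has *tolerance* $\eta$ if $I=[L-\eta,L+\eta]$.

**Lemma 3.2.** *Two skew lines can be* welded*: there are six gauges of tolerance zero, near their common perpendicular, such that every motion close to the identity and obeying them is the restriction of an isometry. The six segments may be perturbed slightly.*

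*Proof.* For a moved pair, $\cosh L=\sum g_{\pm\pm}e^{\pm\lambda_as\pm\lambda_bt}$. The six numbers $g_{\pm\pm},\lambda_a,\lambda_b$ determine the pair up to isometry. It suffices to show that the differentials of the functions $L(s,t)/\lambda_a$ span.

A variation annihilating all of them satisfies $(\cosh L)^{\boldsymbol\cdot}=\dot\lambda_aL\sinh L$. The left side is entire in $s$. For fixed $t$ we have $\cosh L=C\cosh(s-s_1)$ with $C>1$, so $L\sinh L$ has a branch point where this equals $-1$. Thus $\dot\lambda_a=0$. The independence of the functions $e^{\pm s\pm t}$ and $te^{\pm s\pm t}$ now shows that the variation vanishes. ∎

We build a periodic system of rails and gauges. A small parameter $\varepsilon$ enters only through the intervals $I$.

**The frame.** Each cell receives finitely many *frame lines*, which together span $\mathbf H^4$. Any two frame lines in equal or touching cells are welded. A motion close to the identity that obeys the welds is an isometry on the frame lines of any two touching cells. These isometries agree on $\mathbf H^4$, and we normalize them to be the identity. Whenever a gauge below needs a fixed endpoint, we add a frame line through that point, perpendicular to the segment.

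**Pins.** To *pin* $a(s)$ with tolerance $\eta$, choose four fixed points $M_i$ in the hyperplane of $\mathbf H^4$ normal to $a$ at $a(s)$, forming a tetrahedron around $a(s)$. Put a gauge of tolerance $\eta$ from each $M_i$ to $a(s)$. In Minkowski space $a(s)$ is a positive combination of the $M_i$, so these gauges force
$$d(\hat a(s),a(s))=O(\sqrt\eta),\qquad\langle\hat a(s)-a(s),V\rangle=O(\eta)\quad\text{for fixed }V\in\operatorname{span}\{M_i\}.$$
A *speed gauge* is a further gauge of tolerance $\eta$, directed from $a(s)$ to a fixed point of the same hyperplane. It forces $\lambda_a=1+O(\eta)$.

**Variable rails.** These are the stems and two kinds of lines, *sliders* and *elastic lines*. Each is pinned at two points with tolerance $\varepsilon^{3/2}$. Each slider also has a speed gauge with that tolerance.

Every point $\hat a(s)$ is a linear combination of the two pinned points. On bounded intervals its displacement is therefore $O(\varepsilon^{3/4})$, and the part tangent to $\mathbf H^4$ and normal to $a$ is $O(\varepsilon^{3/2})$. Write $\varepsilon x_a(s)$ for the part along $a$. Then
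$$x_a(s)=x_a(0)+s\,\frac{\lambda_a-1}{\varepsilon}+O(\varepsilon^{1/2}),\qquad d(\hat a(s),\hat b(t))=L+\varepsilon\big(L_sx_a(s)+L_tx_b(t)\big)+O(\varepsilon^{3/2}).$$
In particular a slider carries a single value $x_a$, up to $O(\varepsilon^{1/2})$.

**Affine relations.** The Hessian of $L$ is positive definite at the common perpendicular, so $(L_s,L_t)$ takes all small values nearby. Hence a gauge from a frame line can confine $x_a$ to any interval. We confine every slider in this way to a fixed large interval.

Likewise, a gauge between two sliders can impose any affine relation between their values, to any prescribed accuracy. A suitably placed new slider can copy the value $x_b(t)$ of any variable rail at a given $t$. The values $x_1,x_2,x_3$ of an elastic line at $t=1,2,3$ are subject only to $x_1-2x_2+x_3=0$. Together these operations give every affine relation among three sliders. We use intervals of positive width, so that the segments may be perturbed slightly.

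**Complementarity.** On a tripod, give $c_\pm(s_0)$ pins of a standard shape and speed gauges, with tolerance $C_0e^{-s_0}\varepsilon$. Here $s_0$ is large and $C_0$ is independent of $s_0$. Put $x^+=x_{c_0}(0)$ and $x^-=(\lambda_0-\lambda_+)/\varepsilon\ge0$. The values of the stem at $1$ and $2$ are $x^++x^-$ and $x^++2x^-$, up to $O(e^{-s_0})$ once $\varepsilon$ is small. So sliders can copy $x^\pm$.

Let $N$ be the original direction of the stem, regarded as a vector in Minkowski space. All three directions move by $O(\sqrt\varepsilon)$, and $|b_--1|\le b_0$. Hence $\langle e_++e_-,N\rangle=-b_0(1+O(\sqrt\varepsilon))$. Pairing $\hat c_+(s_0)+\hat c_-(s_0)$ with $N$ gives
$$2\varepsilon x^+\cosh(\lambda_+s_0)-b_0\big(1+O(\sqrt\varepsilon)\big)\sinh(\lambda_+s_0)=O(e^{-s_0}\varepsilon).$$
Since $b_0\ge0$ and $b_0x^-=0$, the pair $(x^+,x^-)$ is complementary up to $O(e^{-s_0})$.

Conversely, take a bounded complementary pair. Move the centre by $\varepsilon x^+$ along the stem, keep the three ideal endpoints, and use the speeds $1,1,1+\varepsilon x^-$. Then (3.1) holds with $b_-=1$. The points $c_\pm(s_0)$ move by $\varepsilon x^+e^{-s_0}+O(\varepsilon^2)$, so the gauges are obeyed if $C_0$ is large.

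**Assembly.** Give each cell one slider for each variable it may have to hold under Lemma 3.1(3). For every gate that could be placed among these sliders, add the rails and gauges realizing it. This is a periodic system with finitely many orbits.

We put it in general position. The rails have distinct ideal endpoints, none on $\partial\mathbf H^2$. The pieces meet only at their prescribed points, and segments with a common endpoint have different directions.

To achieve this, place in turn the variable rails, the gauges between them, the remaining gauges with their frame lines, and the welds. A point off two skew rails lies on at most one segment joining them, so the segments meeting a given curve form a null set. The segments of a pin, and the new frame lines, can be turned within three-dimensional hyperplanes. Each piece has bounded projection to $\mathbf H^2$. Passing first to a finite-index subgroup of $\Gamma$ therefore keeps it away from its own translates.

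For a given $X$, retain the frame lines and welds of the cells meeting a large disc, together with the rails and gauges used by its circuit. Further cells can be added in order of distance, one frame line at a time, each line adding two ends. A spare tripod changes the parity. So every sufficiently large number $k$ of ends occurs.

In summary, for small $\varepsilon$:

- A motion close to the identity that obeys the gauges is locally within $O(\sqrt\varepsilon)$ of an isometry. Its slider values satisfy the gates with error at most $1/20$. Near a given cell, this uses only gauges at bounded distance.
- Each exact solution in Lemma 3.1(2) is realized by a motion in $\mathbf H^4$ that obeys the gauges, fixes all ideal endpoints, and depends continuously on $\zeta$.

### 3.3. The network

We replace each gauge by a thin *ladder* of segments called *strings*. Each string is given a *rest length*, and its *strain* is its length divided by its rest length. For a small width $\ell$, the ladder of a gauge from $a(s)$ to $b(t)$ is as follows. Heights are measured from $a$.

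| String | Position | Approximate strain |
|---|---|---|
| two sides | $a(s)$ to $b(t)$, and $a(s+\ell)$ to $b(t+\ell)$ | 1.01 |
| rung | between the sides, at height $2\ell$ | 1.02 |
| $T_1$ | $a(s+\ell/2)$ to the midpoint of the rung | 1.03 |
| $T_1'$ | midpoint of $T_1$ to the first side, at height $\ell$ | 1.03 |
| $T_2$ | between the sides, at height $4\ell$ | 1.03 |
| $T_2'$ | quarter point of $T_2$ to the quarter point of the rung | 1.03 |

Ladders whose gauges share an endpoint are shifted along the rails by different multiples of $3\ell$.

Take $h\ll\ell$. Subdivide the rails into edges of length $h$ and the strings into edges of rest length $h$, moving each attachment point to a nearby vertex. The resulting connected graph is the *network*, and we write $d^0$ for distance in this reference position.

A vertex has degree two or is a *junction*. At a junction, two edges belong to a *carrier*, and the third belongs to an attached string or stem. The *depth* $D_j$ of a vertex is its $d^0$-distance from the set of junctions.

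A *placement* is a map $\xi$ from the vertices to $\mathbf H$. Its *distortion* is
$$\sup\Big\{\big|\log\big(d(\xi_j,\xi_l)/d^0(j,l)\big)\big|:\ 0<d^0(j,l)\le R\Big\}.$$
It is *taut* if two conditions hold. At each vertex of degree two, the edges have equal lengths and opposite directions. At each junction, (3.1) holds with edge lengths in place of speeds and the signs $\pm$ referring to the carrier.

The *reading* of a slider is $(d(\xi_j,\xi_l)-d^0(j,l))/(\varepsilon L_t)$, where $j,l$ are the ends of a side of the ladder that confines its value. Readings are continuous and invariant under isometries.

**Proposition 3.3.** *The constants $R,\delta,\varepsilon,\ell,h,K$ and the rest lengths can be chosen so that the following statements hold.*

*(a) A placement of distortion at most $\delta$ reduces no distance by more than a factor of $2$. Its image is a regular set whose links are the edges. The graph has no nontrivial automorphism.*

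*(b) A taut placement of distortion at most $\delta$ has distortion at most $\delta/3$, and its readings satisfy the gates with error at most $1/10$. At vertices of depth at most $D$, this uses only the placement within a distance $R'(D)$. These neighbourhoods have finitely many types.*

*(c) There is a continuous family $\xi_\zeta$, $\zeta\in X$, of taut placements in $\mathbf H^4$ with distortion at most $\delta/3$ and fixed ideal endpoints. Their readings are within $1/10$ of the exact solutions. At each junction other than a tripod centre, the third edge is longer than the carrier's edges by a fixed amount.*

*Proof.* (a) The cells fill a disc up to bounded error, and each rail passes at bounded distance from its cell. So the network is quasiconvex, with a constant independent of $\ell$ and $h$.

Choose $R$ large in terms of this constant and the sizes of the gauges. Then choose $\delta\le\min(10^{-3},1/R)$, small enough for Lemma 3.2 and for all angles at vertices to change by at most one degree. Along any segment between vertices, pick nearby vertices spaced about $R/5$ apart. Their images form a broken geodesic with long sides and bounded Gromov products at the corners. By the local-to-global principle [CDP, Chapter 3], this stays uniformly close to a geodesic and loses only a bounded length at each corner. This gives the distance bound and conditions (2) and (3) of Definition 2.1. Condition (1) holds because edges have length about $h$ and junction angles exceed $85^\circ$.

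To remove automorphisms, change the number of edges of each finite path between consecutive junctions by a bounded amount. Arrange that paths meeting at a junction have different residues modulo $7$, using five residues. Give the remaining two residues to one pair of paths with exactly one common junction. An automorphism fixes that junction, and then everything by connectedness. These changes move attachment points by $O(h)$.

(b) The strains in the table and (3.1) force $b_0=0$ at every junction except the tripod centres and the junctions of $T_i'$ with $T_i$. So the rails undergo a motion, and all strings except possibly $T_1,T_2$ are straight.

Let $\lambda_i,\lambda_i'$ be the strains of $T_i,T_i'$ computed with $T_i$ straightened. We claim that
$$\lambda_i\le\lambda_i'.\tag{3.2}$$
If $b_0=0$, this is part of (3.1). If $b_0>0$, the three branches at the junction have a common strain $\lambda>\lambda_i$. Their directions have a vanishing positive combination. By convexity of distance, the junction therefore minimizes the largest of the three strains. So $\lambda\le\max(\lambda_i,\lambda_i')$, which gives $\lambda_i<\lambda\le\lambda_i'$ and proves (3.2).

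Let $\hat L$ be the moved length of the gauge. At scale $\ell$, the ladder is a Euclidean parallelogram whose two directions are stretched by $\lambda_a$ and $\hat L/L$. Up to relative errors $O(\ell+h/\ell)$, the strains $\lambda_1',\lambda_2$ are thus proportional to $\lambda_a$, and $\lambda_1,\lambda_2'$ are proportional to $\hat L$. Given $I=[I_1,I_2]$ and $\eta_1>0$, we tune the rest lengths of $T_1',T_2'$ so that (3.2) reads
$$I_1-\eta_1\le\hat L/\lambda_a\le I_2+\eta_1,$$
with errors less than $\eta_1/2$.

Fix $\varepsilon$ small. A bounded group of cells involves boundedly many rails, which span a subspace of bounded dimension. By compactness, if $\eta_1$ is small, the motion of these rails is as close as we wish to one that obeys their gauges exactly. Section 3.2 then gives the assertion about readings and shows that the motion is nearly an isometry.

It remains to bound the distortion, uniformly in $\ell$. The ladders lie in fixed ruled strips, which are embedded because the rails are skew. The strips and rails meet one another nontangentially. A motion near the identity deforms each strip by a map that is $C^1$-close to the identity. It therefore deforms their union with bi-Lipschitz constant near $1$. Finally, $\lambda_i\le\lambda\le\lambda_i'$ shows that a bent $T_i$ deviates from straightness by an arbitrarily small fraction of $\ell$. The distortion is thus at most $\delta/3$ when $\varepsilon,\eta_1,\ell,h/\ell$ are chosen small, in this order.

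(c) Use the motions from Section 3.2 and keep all strings straight. These motions obey the gauges, so (3.2) holds with a fixed margin. ∎

## 4. Linear Analysis

### 4.1. Function spaces

Let $Y$ be regular. Put $\omega(\rho)=\rho\log(e/\rho)$ for $\rho\le1$, and $\omega(\rho)=1/\rho$ for $\rho\ge1$. Define
$$w_{yz}=\begin{cases}\omega(\rho_{yz})&z\text{ near }y,\\ e^{-nd(y,z)/6}&z\text{ far from }y,\end{cases}\qquad w_y=e^{-n}+\sum_{z\text{ near }y}w_{yz},\qquad m_y=\int w_y\,d\mu_y.$$
Then $w_y\le C$ and $\sum_{z\ne y}e^{3d(y,z)}w_{yz}\le Cw_y$.

For a link, (2.1) shows that the density $\omega(\rho_{yz})(1-t^2)^{n/2-1}$ has its largest exponential rate only at $t=t_0$. Hence
$$\int w_{yz}\,d\mu_y=e^{-n\Psi(d)+O(\log n)}.\tag{4.1}$$
Moreover, the normalized measure $w_{yz}\mu_y$ gives exponentially small mass to the complement of any fixed neighbourhood of $t=t_0$. By (2.2), pairs that are not links contribute at most $e^{-cn}m_y$ to $m_y$. In particular, $m_y\le e^{-cn}$.

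We use the norm
$$\|\phi\|_y=\|\phi\|_\infty+m_y^{-1/2}\|\phi\|_{L^2(\mu_y)}.$$

### 4.2. The Jacobi operator of a bubble

On the sphere of $y$, put $\mathcal D=-\Delta/n$. A computation gives
$$n(P_y-p)=c_n(\mathcal D-1)M^{-1},\qquad c_n\to4\sigma.$$
Here $M=1$ if $\sigma=1$, and $M=(1-\frac2{n^2-4}\Delta)^{-1}$ if $\sigma=2$. In both cases $M$ preserves positivity and $M1=1$. Let $G$ be the inverse of $n(P_y-p)$ on the orthogonal complement of the first harmonics, extended by zero on them.

**Lemma 4.1.** *We have $\|Gg\|_y\le C\|g\|_y$. If $|g|\le w_y$, then $\|Gg\|_y\le C/n$.*

*Proof.* The $l$th eigenvalue of $\mathcal D$ is at least $l$, and its multiplicity is at most $\binom{n+l}{l}$. Write
$$c_nG=M\Big(\int_0^Te^se^{-s\mathcal D}\,ds+B_T\Big).$$
The multiplier of $B_T$ in degree $l$ is at most $(1+T)e^{T-Tl}$ in absolute value. Its kernel is therefore bounded by $(1+T)e^T(1-e^{-T})^{-n-1}$. For any fixed $\nu>0$, a large fixed $T$ gives
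$$\|Gg\|_\infty\le C\big\|(1+\mathcal D)^{-1}|g|\big\|_\infty+Ce^{\nu n}\|g\|_1.\tag{4.2}$$
The multiplier of $G$ in degree $l$ is $O(1/(1+l))$. For small $c$, the harmonics of degree at most $cn$ span a space of dimension at most $Ce^{\nu n}$. Thus
$$\|Gg\|_2\le C\|g\|_2,\qquad\|Gg\|_2\le\frac Cn\|g\|_2+Ce^{\nu n}\|g\|_1.$$
Choose $\nu$ so that $e^{\nu n}m_y^{1/2}\le e^{-cn}$. The first assertion follows, as does the $L^2$ part of the second.

It remains to prove $(1+\mathcal D)^{-1}\omega(\rho)\le C/n$ for $\rho=\rho_{yz}$ with $z$ near $y$. The first two $t$-derivatives of $\log\rho$ are comparable to $n$. So $|\nabla\log\rho|^2+|\Delta\log\rho|\le Cn^2$ everywhere. For $t\ge t_0/2$ we have $-\Delta\log\rho\ge cn^2$, and for $t<t_0/2$ we have $\log\rho\le-cn$. For a small fixed $\eta$, the bounded positive function
$$V=\int_{-\infty}^{\log\rho}e^{-\eta|s|}\,ds$$
therefore satisfies $(1+\mathcal D)V\ge cn\,\omega(\rho)-Cne^{-cn}$. Apply the positive operator $(1+\mathcal D)^{-1}$. ∎

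## 5. Nonlinear Analysis

### 5.1. Solving modulo the first harmonics

We seek $u=\sum u_y$ with $u_y=U_y(1+\phi_y)$. Set
$$q_y=\frac{u_y}u,\qquad\chi_y=\frac{q_y^3}{\sum q_z^3},\qquad f_y=\frac{n\chi_y}{U_y^p}\Big(u^p-\sum_zu_z^p\Big)=\Big(\frac{u_y}{U_y}\Big)^p\frac{q_y^{3-p}}{\sum q_z^3}\;n\Big(1-\sum_zq_z^p\Big).$$
Let $\partial_z$ denote differentiation with respect to $\log u_z$. If all the ratios $u_z/U_z$ are bounded above and below, then
$$|f_y|+|\partial_yf_y|\le C\sum_{z\ne y}w_{yz},\qquad|\partial_zf_y|\le Cw_{yz}\quad(z\ne y).\tag{5.1}$$
To see this, use (2.3), the inequality $n(q-q^p)\le Cq\log(1/q)$, and the identity $\partial_z\sum q_v^p=p\,(q_z^p-q_z\sum q_v^p)$. Each contribution is bounded by $C\pi_y\pi_z\log(e/\pi_z)\le Cw_{yz}$.

We also need that $f_y$ is almost local: deleting the bubbles beyond a distance $r\ge K_1$ from $y$ changes $f_y$ by at most $e^{-nr/6}$. At a point where some deleted $U_v$ exceeds $U_y$, Lemma 2.2 gives a retained bubble exceeding $e^{nr/5}U_y$. Both values of $f_y$ are then $O(e^{-nr/5})$. At other points, (2.3) bounds the deleted $q_v$ directly. The bounds (2.3) and (5.1) persist after deletion, because the midpoint of a far retained pair lies deep inside the ball.

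Put $\mathcal Q(\phi)=n\big((1+\phi)^p-1-p\phi\big)$, so that $|\mathcal Q|\le C\phi^2$ and $|\mathcal Q'|\le C|\phi|$. We solve
$$\phi_y=G\big(f_y+\mathcal Q(\phi_y)\big),\qquad y\in Y.\tag{5.2}$$

**Proposition 5.1.** *The system (5.2) has a unique solution with $\|\phi_y\|_y\le C/n$ for all $y$. It is equivariant under isometries, and $|\nabla\phi_y|\le C$. If $y\in Y\cap Y'$ and $\mathfrak d=\mathfrak d_y(Y,Y')$, then $\|\phi_y-\phi_y'\|_\infty\le C\mathfrak d$. If $\mathfrak d\le c/n$, then also $\|\phi_y-\phi'_y\|_y\le C\mathfrak d$.*

*Proof.* By (5.1) and Lemma 4.1, the right side of (5.2) preserves this set and is a contraction with constant $C/n$. We prove the other estimates for each Picard iterate, starting from zero.

Each iterate satisfies $\|\Delta\phi_y\|_\infty\le Cn$. The dimension-free bound $\|\nabla e^{s\Delta}\|_{\infty\to\infty}\le s^{-1/2}$ [BGL, §4.7], used up to $s=n^{-2}$, then gives $|\nabla\phi_y|\le C$.

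Suppose an iterate satisfies the Lipschitz estimates with constant $\mathcal L$, for all pairs of regular sets. For $\mathfrak d>c/n$ the estimate for the next iterate is trivial. Otherwise define $r\ge K_1+1$ by $e^{3r}\mathfrak d=1/n$. Each $z\in Y$ with $d=d(y,z)\le r$ has a unique partner $z'\in Y'$ within distance $e^{3d}\mathfrak d$. Translating $z'$ to $z$ and using the gradient bound, we find
$$|\log u_z-\log u'_{z'}|\le C(n+\mathcal L)\,e^{3d}\,\mathfrak d.$$
Deleting all other points costs at most $Cn\mathfrak d\,e^{-n}$. So (5.1) gives $|f_y-f_y'|\le C(n+\mathcal L)\mathfrak d\,w_y$. By Lemma 4.1, the next iterate has constant $C(1+\mathcal L/n)$. These constants stay bounded. ∎

Write $u_Y$ for the resulting function. Define
$$Z_y=U_y^p\theta_y,\qquad F_y=\int\big(f_y+\mathcal Q(\phi_y)\big)\theta_y\,d\mu_y\in T_y\mathbf H.$$
Summing the equations for the $u_y$ gives
$$n(Pu_Y-u_Y^p)=-(n+1)\sum_yF_y\cdot Z_y.\tag{5.3}$$
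We call $Y$ *balanced* if all the *forces* $F_y$ vanish. In that case $u_Y$ solves (1.1).

### 5.2. The forces

**Proposition 5.2.** *We can write*
$$F_y=\sum_{z\sim y}e^{-n(\Psi(d(y,z))+\beta_{yz})}\,(e_{yz}+\gamma_{yz}),\qquad|e_{yz}+\gamma_{yz}|=1,$$
*where $\beta_{yz}$ and $\gamma_{yz}$ are equivariant and $o(1)$. If $\mathfrak d=\mathfrak d_y(Y,Y')\le c$, then their values on corresponding links differ by $o(1)\,\mathfrak d$.*

*Proof.* **Separating the links.** If only $y$ and $z$ are present, $f_y$ equals
$$f_{yz}=(1+\phi_y)^p\,\Omega\Big(\rho_{yz}\frac{1+\phi_z}{1+\phi_y}\Big),\qquad\Omega(\rho)=n\,\frac{(1+\rho)^p-1-\rho^p}{1+\rho^3}.$$
Fix a link $y\sim z$ with midpoint $m$. Given $t$, the component of $\theta_y$ normal to $e_{yz}$ is uniform on a sphere. Under $w_{yz}\mu_y$, each product $\theta_y\cdot e_{yv}$ therefore concentrates exponentially at $t_0\,e_{yz}\cdot e_{yv}$. At that value, for $v\ne y,z$,
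$$\rho_{yv}^{-1/\alpha}=\frac{\cosh d(m,v)}{\cosh(d/2)}=\frac{\cosh d(y,v)+\cosh d(z,v)}{1+\cosh d}\ge1+c,$$
by Definition 2.1(1). Far points $v$ are handled by (2.2) and Chebyshev's inequality. For a small fixed $\nu$, the set
$$E_z=\Big\{|\log\rho_{yz}|\le\nu n,\ \ \sum_{v\ne y,z}\rho_{yv}\le e^{-3\nu n}\Big\}$$
thus carries all of $w_{yz}\mu_y$ except a mass $e^{-cn}m_y$.

The sets $E_z$ are disjoint. On $E_z$, deleting the other bubbles changes $f_y$, $\partial_yf_y$ and $\partial_zf_y$ by at most $Cne^{-3\nu n}\le e^{-\nu n}w_{yz}$. Together with (5.1), this bounds $f_y-\sum_{z\sim y}f_{yz}$ and its weighted derivatives by a function of integral $e^{-cn}m_y$.

Also $\int|\mathcal Q(\phi_y)|\,d\mu_y\le Cm_y/n^2$. So the remainder
$$\mathcal R=F_y-\sum_{z\sim y}\int f_{yz}\theta_y\,d\mu_y$$
is $O(m_y/n^2)$. When $\mathfrak d\le c/n$, the comparison in Proposition 5.1 shows that it varies by $O(m_y\mathfrak d/n)$.

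**A single link.** Put $\Phi(d)=\int\Omega(\rho_{yz})\,t\,d\mu_y$. In the relevant range, $\Omega$ is comparable to $\omega$ for $\rho\le1$, and $\Omega\le C\omega$ for $\rho\ge1$. Since the density of $t$ decreases for $t>0$, the integral $\Phi(d)$ is comparable to (4.1). To differentiate it in $d$, use $\rho$ as the variable of integration. The leading term comes from the factor $(1-t^2)^{n/2-1}$, and the measure concentrates where $t=t_0$. This gives
$$-\tfrac1n\log\Phi\longrightarrow\Psi\quad\text{in }C^1([0.9h,1.1h]).$$

The first two derivatives of $\Omega$ in $\log\rho$ are $O(\Omega)$. Hence $f_{yz}=\Omega(\rho_{yz})(1+b)$ with $|b|\le C/n$. When $\mathfrak d\le c/n$, rotate $Y'$ by $O(\mathfrak d)$ so that the two links are aligned. By Proposition 5.1, $\Omega b$ then varies by at most $C\mathfrak d\,\Omega$. For a unit vector $e\perp e_{yz}$, the conditional mean of $|\theta_y\cdot e|$ given $t$ is $O(n^{-1/2})$.

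Distribute $\mathcal R$ among the links in proportion to $\Phi$. We obtain
$$F_y=\sum_{z\sim y}\Phi(d(y,z))\,(e_{yz}+\mathcal R_{yz}).$$
The component of $\mathcal R_{yz}$ along the link is $O(1/n)$ and varies by $O(\mathfrak d)$. The normal component is $O(n^{-3/2})$ and varies by $O(n^{-1/2}\mathfrak d)$. For $\mathfrak d>c/n$, the bounds on the variation follow from the bounds on the size. Taking lengths and directions proves the proposition. ∎

### 5.3. Balanced placements

We return to the network and identify a placement with its image. At a vertex $j$ other than a tripod centre, let $d_\pm,e_\pm$ be the lengths and directions of the two edges of the chain passing through $j$. Define the *defect*
$$\kappa_j=\big(\Psi(d_+)-\Psi(d_-),\ (e_++e_-)^\perp\big),$$
where $\perp$ denotes projection normal to $e_+$.

Suppose $j$ has degree two, or its third edge is longer than the other two by a fixed amount. In the second case the third force is exponentially smaller, and we absorb it into $\beta$ and $\gamma$. By Proposition 5.2,
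$$F_j=0\iff\kappa_j=\mathcal E_j(\xi),\tag{5.4}$$
where $\mathcal E_j$ and its Lipschitz constant with respect to $\mathfrak d$ are $o(1)$. By symmetry, $\mathcal E_j$ vanishes on a straight, equally spaced, two-sided chain.

Now let $j$ lie deep in an end. All vertices within $d^0$-distance $D_j-C$ of $j$ belong to that end. Compare $\xi$ with the straight chain extending an edge at $j$. A defect displaces the vertices at distance $r$ from it by $O(e^{1.1r})$ times its size. By Proposition 3.3(a), the weight in $\mathfrak d$ is at most $e^{-3d^0/2}$. Hence
$$|\mathcal E_j|\le o(1)\Big(e^{-D_j}+\sup_le^{-d^0(j,l)}|\kappa_l|\Big),\tag{5.5}$$
where $l$ runs over the same end.

**Proposition 5.3.** *For $n$ large, independently of $X$ and $k$, a balanced placement of distortion at most $\delta$ has distortion at most $\delta/2$. Its readings form an approximate solution of the circuit. Each of its ends is asymptotic to a straight, equally spaced chain.*

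*Proof.* Consider neighbourhoods of radius $R'(D)$ in balanced placements with $n\to\infty$. They have finitely many types and span subspaces of bounded dimension, so a subsequence converges.

The limit is taut. At a vertex of degree two, this is (5.4). At a junction, two directions are nearly opposite and the third is nearly perpendicular to them. Balancing forces the two carrier forces to be comparable and the third to be at most comparable to them. By Proposition 5.2, the limit then satisfies (3.1). Proposition 3.3(b) now gives the assertion about readings, and bounds the distortion by $\delta/3+o(1)$ up to any fixed depth.

On an end, multiply (5.5) by $\min(e^{D_j/2},N)$, take the supremum, and let $N\to\infty$. This gives $|\kappa_j|\le o(1)e^{-D_j/2}$. The total variation of the edge lengths and the total bending are therefore $o(1)$, and the remaining assertions follow. ∎

**Proposition 5.4.** *For $n$ large, independently of $X$ and $k$, there is a continuous family of balanced placements indexed by $\zeta\in X$. They have distortion at most $\delta$ and the same ideal endpoints as $\xi_\zeta$. Their readings are within $1/5$ of the exact solutions.*

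*Proof.* We first put the equations at a tripod centre in the form (5.4). In $\xi_\zeta$, the numbers $b_0$ and $\tau=\Psi(d_0)-\Psi(d_+)$ are complementary. Set
$$b^{(n)}=b_0+n^{-1}e^{-n\tau}.$$
Then $b^{(n)}\to b_0$ and $-\frac1n\log b^{(n)}\to\tau$, uniformly in $\zeta$. We require $F_j=0$, and also that the force along the stem be $b^{(n)}$ times the force along $c_+$. Regard $b_0$ and $\tau$ as given. By Proposition 5.2, these requirements take the form $\kappa_j=\mathcal E_j$, with the same bounds as before, for the defect
$$\kappa_j=\Big(\Psi(d_0)-\Psi(d_+)-\tau,\ \ \Psi(d_+)-\Psi(d_-),\ \ \Big(\frac{e_++b_0e_0}{|e_++b_0e_0|}+e_-\Big)^\perp\Big).$$
By Proposition 3.3(c), the form (5.4) holds near $\xi_\zeta$ at all other vertices. All defects of $\xi_\zeta$ vanish. By equivariance, we may work in $\mathbf H^4$.

For a small fixed $\eta$, let $\mathcal K=\{\kappa:|\kappa_j|\le\eta e^{-D_j/2}\}$. This set is compact in the weaker norm $\|\kappa\|=\sup_je^{-D_j/2}|\kappa_j|$. For $\kappa\in\mathcal K$, we construct a placement $\xi(\zeta,\kappa)$ near $\xi_\zeta$ with these defects.

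- On a line, one edge and the defects determine the chain step by step. Here the bends are read in a frame carried along the chain. A defect at depth $D$ moves the ideal endpoint by $O(e^{-0.9D})$ times its size. The two endpoints depend nondegenerately on the transverse position and the direction of the initial edge. We adjust these to keep the endpoints fixed, retaining the length and the longitudinal position of that edge.
- On a tripod, we do the same with the three edges at the centre. At the reference tripod, the linearized problem splits into the one for a line and the one for a ray from a given point. It is therefore uniquely solvable there and nearby.
- We insert the strings in the order of the table, each with its two endpoints already given. This is a finite, nondegenerate two-point problem.

The implicit function theorem applies uniformly, because the rails are treated independently and the strings have boundedly many levels. A change of $\kappa$ moves vertices of bounded depth by $O(\|\kappa-\kappa'\|)$. It changes the edge lengths and bends at depth $D$ by $O(e^{D/2}\|\kappa-\kappa'\|)$. After aligning the two placements and their frames at $j$, the estimate used for (5.5) gives
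$$\mathfrak d_{\xi_j}\le Ce^{D_j/2}\|\kappa-\kappa'\|.$$

So $\kappa\mapsto\mathcal E(\xi(\zeta,\kappa))$ has Lipschitz constant $o(1)$. By (5.5), it maps $\mathcal K$ into itself. Its unique fixed point is continuous in $\zeta$ and yields a balanced placement. The bounds on distortion and readings hold if $\eta$ is small. ∎

## 6. Local Uniqueness

Suppose $Y'$ is obtained from $Y$ by moving each point $y$ by a vector $a_y$, with $\|a\|=\sup|a_y|\le n^{-5/4}$. We claim that
$$\int(u_{Y'}-u_Y)Z_y\,d\theta=\tfrac12a_y+o(1)\|a\|.\tag{6.1}$$
The term $U_{y'}-U_y$ contributes $\frac\alpha{n+1}a_y+O(n\|a\|^2)$. Since $\phi_y$ and $\phi'_{y'}$ are orthogonal to the first harmonics, they contribute $O(n\|a\|\,\|\phi'_{y'}\|_1)$. By Proposition 5.1 and (2.2), the other bubbles contribute $O(ne^{-cn}\|a\|)$. This proves (6.1).

**Lemma 6.1.** *If $u_Y=u_{Y'}$, then $Y=Y'$.*

*Proof.* Let $y\in Y$. By (2.2), outside a set of $\mu_y$-measure $o(1)$ we have $u_Y/U_y=1+O(1/n)$, and the bubbles of $Y'$ farther than $h/3$ from $y$ are negligible. So exactly one $y'\in Y'$ lies within $h/3$ of $y$, and $U_{y'}/U_y=1+O(1/n)$ on most of the sphere. Comparing two values of $t$ that differ by $cn^{-1/2}$ gives $d(y,y')=O(n^{-3/2})$. The same holds with $Y$ and $Y'$ exchanged. Now (6.1) gives $\|a\|=0$. ∎

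From now on $n$ is fixed and large, and constants may depend on it.

**Lemma 6.2.** *Let $Y$ be a balanced placement of distortion at most $\delta$, or a straight, equally spaced chain that is regular. Put $L=P-pu_Y^{p-1}$. Suppose that $|W|\le u_Y$, that $\int WZ_y\,d\theta=0$ for all $y$, and that $LW=\sum a_y\cdot Z_y$ with bounded coefficients. Then $W=0$.*

*Proof.* Let $g$ be smooth and compactly supported away from the punctures. Consider the linear system
$$\psi_y=b_y\cdot\theta_y+G\Big(\sum_z\frac{\partial_zf_y}{1+\phi_z}\,\psi_z+\mathcal Q'(\phi_y)\psi_y+\frac{n\chi_yg}{U_y^p}\Big),\qquad b_y=-(n+1)\sum_{z\ne y}\int U_z\psi_zZ_y\,d\theta.$$
By (2.2), (5.1) and Lemma 4.1, it is a contraction in the norm $\sup_ye^{d(o,y)}\|\psi_y\|_\infty$, for a fixed $o\in Y$.

Put $\psi=\sum U_y\psi_y$. The choice of $b_y$ gives $\int\psi Z_y\,d\theta=0$. Summing the equations and using $\sum_yU_y^pf_y=n(u^p-\sum u_z^p)$, we find $L\psi=g+\sum a_y'\cdot Z_y$ with exponentially decaying coefficients. In the cylindrical gauge, $W$ is bounded on the ends and $\psi$ decays exponentially. So we may integrate by parts:
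$$\int Wg=\int W\,L\psi=\int\psi\,LW=0.$$
Since $g$ is arbitrary, $W=0$. ∎

**Proposition 6.3.** *Let $Y$ be a balanced placement of distortion at most $\delta$, and suppose that $u^i\to u_Y$ in $\mathcal M_k$. For large $i$, we have $u^i=u_{Y^i}$ for a balanced placement $Y^i$ of distortion at most $\delta$.*

*Proof.* **Step 1: uniform approximation.** By Proposition 5.3, each end of $Y$ converges to a straight, equally spaced chain. That chain is balanced by symmetry, so its solution $v$ is a Delaunay solution. The function $v$ is symmetric about the points of the chain and is within a factor $1+O(1/n)$ of the sum of their bubbles. Its maxima therefore occur exactly at those points.

Write $u^i$ in cylindrical coordinates about its corresponding puncture. The Hamiltonians converge to that of $v$. By (F1) and (F2), every sequence of translates going to infinity along the cylinder subconverges to a translate of $v$.

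Define $Y^i$ as follows. Keep the points of $Y$ up to a depth that tends to infinity slowly with $i$. Beyond that depth, put points on the axis at successive peaks of the spherical mean of $u^i$, one for each peak of the approximating translate of $v$. Then $Y^i$ is a placement whose distortion is below $2\delta/3$ for large $i$. Moreover,
$$\eta_i:=\|u^i/u_{Y^i}-1\|_\infty\longrightarrow0.$$
Indeed, given any sequence of points of the sphere, recentre at the dominant bubbles. By Proposition 5.1, the two functions then subconverge to the same limit, which is either $u_Y$ or a Delaunay solution.

**Step 2: orthogonality.** Put $\Theta_y=\int(u^i-u_{Y^i})Z_y\,d\theta=O(\eta_i)$. Move the points of $Y^i$ by vectors $a_y=O(\eta_i)$. By (6.1), the map $a\mapsto a+2\Theta$ is a contraction; the variation of $Z_y$ adds only $O(\eta_i)$ to its Lipschitz constant. We may therefore assume that $\Theta_y=0$ for all $y$, still with $\eta_i\to0$.

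**Step 3: equality.** Subtract (5.3) from the equation for $u^i$, and test against $U_y\theta_y$. The matrix with entries $\int Z_z\otimes U_y\theta_y\,d\theta$ is diagonally dominant by (2.2). Hence $\sup_y|F_y(Y^i)|=O(\eta_i)$.

Suppose that $\eta_i>0$ along a subsequence, and put $W^i=(u^i-u_{Y^i})/\eta_i$. Choose points at which $|W^i|\ge\frac12u_{Y^i}$, and recentre at the bubbles that dominate there. The chosen points then stay away from the punctures. The sets subconverge to an isometric copy of $Y$ or to a straight chain. By elliptic estimates, $W^i$ subconverges to a nonzero function satisfying the hypotheses of Lemma 6.2. This is a contradiction.

So $\eta_i=0$ for large $i$, and all the forces of $Y^i$ vanish. ∎

## 7. Topology of the Moduli Spaces

*Proof of Theorem 1.1.* The constants $h$ and $K$ of Proposition 3.3 are universal. Choose $n_0$ so that Sections 4–6 apply to them. Take the network of $X$ with $k\ge3$ ends, and let $\mathcal B$ be its set of balanced placements of distortion at most $\delta$, with the topology of pointwise convergence.

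For $\xi\in\mathcal B$, the limit set has $k$ points, one for each end. Near each of them, $u_\xi$ is comparable to the distance to the power $-\alpha$. So the metric is complete and $u_\xi\in\mathcal M_k$. By Propositions 3.3(a) and 5.1, the map $\xi\mapsto u_\xi$ is continuous and equivariant. It is injective, by Lemma 6.1 and the absence of graph automorphisms.

Modulo isometries, $\mathcal B$ is compact. The space $\widehat{\mathcal M}_k$ is Hausdorff, because the Möbius group acts properly on configurations of $k\ge3$ points. So the quotient of $\mathcal B$ is homeomorphic to a compact subset $\mathcal C\subset\widehat{\mathcal M}_k$. Proposition 6.3 shows that $\mathcal C$ is also open.

The readings $x_v$ are thus continuous functions on $\mathcal C$. Define $r$ on $\mathcal C$ to have barycentric coordinates
$$r_v=\frac{\max(0,\ x_v-\frac12)}{\sum_w\max(0,\ x_w-\frac12)}.$$
By Proposition 5.3 and Lemma 3.1(1), the denominator is positive and the point lies in $X$. Extend $r$ by a constant outside the open and closed set $\mathcal C$.

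Let $\iota(\zeta)$ be the solution given by Proposition 5.4. Its singular set $\Lambda\subset\partial\mathbf H^4=\mathbf S^3$ does not depend on $\zeta$. If $\zeta_v=0$, then the reading $x_v$ of $\iota(\zeta)$ is at most $1/5$, so $r_v=0$. Hence the image of $\zeta$ under the composition lies in the smallest simplex containing $\zeta$. The straight-line homotopy joins the composition to the identity. ∎

*Proof of Corollary 1.2.* Apply the theorem, in turn, to a presentation complex, to a Moore space, and to a wedge of spheres or a finite set. A homotopy retraction splits the induced maps on fundamental groups and on homology. ∎
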